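\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\I}{\mathcal I}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fl}{\operatorname{Fl}}
\title{Non-isomorphic flows of isomorphic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ornstein's question, self-similarity, time-$t$ map, unipotent flow}
\subjclass[2020]{Primary 37A10; Secondary 37A17, 37A35, 03E15}

\begin{document}

\begin{abstract}
A mixing probability preserving flow $T=(T_t)_{t\in\R}$ is constructed whose transformations $T_t$, $t\ne0$, are all isomorphic, while the flows $(T_{st})_{t\in\R}$, $s\ne0$, are pairwise non-isomorphic. This settles a question of Ornstein in the form stated by Danilenko and Ryzhikov. Moreover, there is a transformation $S$ such that isomorphism is a non-Borel relation on the flows all of whose non-zero time maps are isomorphic to $S$.
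\end{abstract}

\maketitle

\section{Introduction}

In the early 1970s Ornstein proved that a flow whose time-one map is Bernoulli is determined by that map up to isomorphism \cite{Or}. For other flows the relation between $T=(T_t)_{t\in\R}$ and its individual transformations $T_t$ is much less clear. One side of the problem is to impose a property on all the $T_t$ at once. For instance, Danilenko and Park \cite{DaP} built a rank-one infinite measure preserving flow in which every $T_t$, $t\ne0$, has infinite ergodic index. The other side is to recover the flow from its transformations. This is unresolved even in finite measure: if $T_t$ is isomorphic to $T'_t$ for \emph{every} $t$, must the flows $T$ and $T'$ be isomorphic?

The problem has been studied mainly when $T'$ is a rescaling $T\circ s:=(T_{st})_{t\in\R}$ of $T$. From now on, flows preserve a standard probability measure, and $\cong$ denotes isomorphism. Put
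\[
I(T):=\{s\in\R^*\mid T\circ s\cong T\},\qquad E(T):=\{t\in\R^*\mid T_t\cong T_1\}.
\]
Then $I(T)\subset E(T)$. These invariants were investigated in \cite{FrL} and \cite{DaR}, and the latter paper has examples with $I(T)\ne E(T)$. However, several results suggest that a large $E(T)$ should force self-similarity. One has $I(T)=E(T)$ for weakly mixing simple prime flows \cite{dJR}. For a homogeneous flow of finite volume, if $E(T)$ is uncountable then $I(T)\supset\R^*_+$. By a theorem of Ryzhikov, an ergodic flow with $E(T)$ of positive Lebesgue measure is mixing of all orders, as are the horocycle flows. We refer to the introduction of \cite{DaR} for these facts. Danilenko and Ryzhikov ask there whether $\operatorname{Leb}(E(T))>0$ implies $I(T)\supset\R^*_+$, and they state the following version of a question of D.~Ornstein:
\begin{quote}
\emph{Is there an ergodic flow $T$ such that $E(T)=\R^*$ but $I(T)=\{1\}$?}
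\end{quote}
We show that such a flow exists.

\begin{theorem}\label{A}
There is a mixing flow $T$ of zero entropy with $E(T)=\R^*$ and $I(T)=\{1\}$.
\end{theorem}

Thus the flows $T\circ s$, $s\in\R^*$, are pairwise non-isomorphic, although their time-$t$ maps are isomorphic for each $t$. In fact much more is lost in passing from a flow to its transformations. Given a transformation $S$, let $\Fl(S)$ be the set of flows $T$ on the same space with $T_t\cong S$ for all $t\ne0$.

\begin{theorem}\label{B}
There is a mixing transformation $S$ of zero entropy with the following properties.
\begin{enumerate}
\item[(i)] For each at most countable subgroup $\Lambda\subset\R^*$, and also for $\Lambda=\R^*$, there is $T\in\Fl(S)$ with $I(T)=\Lambda$.
\item[(ii)] There is a continuous map from the space of graphs on $\N$ to $\Fl(S)$ such that two graphs are isomorphic if and only if the corresponding flows are. Hence isomorphism of flows is complete analytic, and so not Borel, on a compact subset of $\Fl(S)$.
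\item[(iii)] No Borel assignment of countable structures to flows is a complete isomorphism invariant on $\Fl(S)$.
\end{enumerate}
\end{theorem}

Theorem \ref{A} is the case $\Lambda=\{1\}$ of (i). For ergodic transformations, isomorphism is not Borel by \cite{FRW} and is not classifiable by countable structures by \cite{FW}. According to (ii) and (iii), both obstructions persist for flows after the isomorphism class of every time-$t$ map has been fixed.

The idea of the proof is as follows. We take a self-similar flow $T^0$ that commutes with an action $\mathbf c$ of the infinite torus $(\R/\Z)^\infty$, and twist it by a real sequence $\theta$:
\[
T^\theta_t:=T^0_t\,\mathbf c(t\theta).
\]
The Heisenberg commutation relation removes every \emph{bounded} twist by a conjugacy. A single transformation $T^\theta_t$ sees $\theta$ only modulo $1/t$, so for it every twist is bounded. The whole flow, on the other hand, remembers a twist that grows fast enough.

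The flow $T^0$ is a compact group extension of an infinite product of unipotent flows. The closest earlier construction is \cite[Theorem 2.1]{DaR}, where a two-point extension destroys some of the self-similarities of a horocycle flow and Ratner's theory controls the isomorphisms. We use an extension in the same spirit, to destroy the conjugacies that remove large twists. We also borrow three familiar devices: cocycles made from almost invariant sets \cite{Sc}, almost invariant sets made from Gaussian variables \cite{CW}, and coding by permutations of Cartesian factors \cite{Ru}.

\section{Preliminaries: unipotent flows and Jacobi groups}

By a flow on $(X,\mu)$ we mean a continuous homomorphism from $\R$ to the group $\Aut(X,\mu)$ with the weak topology. The space of flows carries the topology of uniform convergence on compact sets. Measurable maps are identified mod $0$. We will use Ratner's measure classification \cite{Ra} in the following form.

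\begin{theorem}\label{ratner}
Let $\Gamma$ be a lattice in a connected Lie group $G$. If a probability measure on $G/\Gamma$ is invariant and ergodic under a one-parameter $\operatorname{Ad}$-unipotent subgroup, then it is invariant under a closed connected subgroup $L\subset G$ and is concentrated on a single $L$-orbit.
\end{theorem}

Fix $n\ge3$. Let $W=\R^{2n}$ have the standard basis $p_1,q_1,\dots,p_n,q_n$ and the standard symplectic form $\omega$, so that $\omega(p_i,q_i)=1$. The \emph{Jacobi group} $G_n$ is the set $\Sp(2n,\R)\times W\times\R$ with multiplication
\[
(A,w,z)(A',w',z')=(AA',\,w+Aw',\,z+z'+\omega(w,Aw')).
\]
The elements with $A=1$ form a normal Heisenberg subgroup $H$. The Lie algebra of $G_n$ is $\g_n=\mathfrak{sp}_{2n}\oplus W\oplus\R Z$, where $Z$ is central, $[D,w]=Dw$ and $[w,w']=2\omega(w,w')Z$.

The three summands are pairwise non-isomorphic irreducible $\mathfrak{sp}_{2n}$-modules. Hence the only ideals of $\g_n$ are $0$, $\R Z$, $W\oplus\R Z$ and $\g_n$. This has three consequences.
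\begin{enumerate}
\item[(L1)] Every non-zero ideal of $\g_n$ contains $Z$.
\item[(L2)] $\g_n$ is perfect, i.e. $[\g_n,\g_n]=\g_n$, and its only perfect ideals are $0$ and $\g_n$.
\item[(L3)] If a homomorphism $\g_k\to\g_n$ is onto, then $k=n$ and it is an automorphism.
\end{enumerate}

We need a lattice with no symmetry that reverses the center. The group $\mathrm{PSL}_2(\F_7)$ has two conjugacy classes of subgroups isomorphic to $S_4$, and the elements of $\mathrm{PGL}_2(\F_7)\setminus\mathrm{PSL}_2(\F_7)$ interchange them \cite{At}. Let $O\subset\mathrm{SL}_2(\F_7)$ be the preimage of one such subgroup. Since $-1$ is not a square in $\F_7$,
\begin{equation}\label{chiral}
\text{no element of $\mathrm{GL}_2(\F_7)$ with determinant $-1$ normalizes $O$.}
\end{equation}
Embed $O$ in $\Sp(2n,\F_7)$ by letting it act on the span of $p_1,q_1$ and fix the other basis vectors. Let $\Delta\subset\Sp(2n,\Z)$ be the preimage of $O$ under reduction mod $7$. It has finite index and reduces onto $O$. Then
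\[
\Gamma_n:=\{(A,w,z)\mid A\in\Delta,\ w\in\Z^{2n},\ z\in\Z\}
\]
is a lattice in $G_n$. Let $X_n:=G_n/\Gamma_n$, with invariant probability measure $\mu_n$.

Define $N\in\mathfrak{sp}_{2n}$ by $Np_2=p_1$, $Nq_1=-q_2$, and $N=0$ on the other basis vectors. Then $N^2=0$. For $s\in\R^*$, let $A_s$ multiply $p_1,p_3$ by $s$, multiply $q_1,q_3$ by $s^{-1}$, and fix the other basis vectors. Put
\begin{alignat*}{2}
u(t)&:=(1+tN,\,tp_3,\,0),&\qquad b(v)&:=(1,\,-\tfrac v2q_3,\,0),\\
c(z)&:=(1,0,z),& d(s)&:=(A_s,0,0).
\end{alignat*}
These four maps are homomorphisms, $c(z)$ is central, $u(t)$ is $\operatorname{Ad}$-unipotent, and
\begin{equation}\label{rel}
\begin{gathered}
b(v)u(t)b(v)^{-1}=u(t)c(vt),\\
d(s)u(t)d(s)^{-1}=u(st),\qquad d(s)b(v)d(s)^{-1}=b(v/s).
\end{gathered}
\end{equation}
The elements $c(z)$ define a free action of $\R/\Z$ on $X_n$. For $\theta\in\R$, we denote by $U^\theta$ the unipotent flow
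\[
U^\theta_tx:=u(t)c(\theta t)x,\qquad x\in X_n.
\]

Let $\bar G_n:=G_n/c(\R)=\Sp(2n,\R)\ltimes W$. This group acts on the manifold $\bar X_n:=c(\R)\backslash X_n$. The $W$-orbits in $\bar X_n$ are tori of dimension $2n$. They are the fibers of the projection onto $Y_n:=\Sp(2n,\R)/\Delta$. Thus $L^2(Y_n)\subset L^2(\bar X_n)\subset L^2(X_n)$, and we put $\mathcal H:=L^2(\bar X_n)\ominus L^2(Y_n)$. The next lemma is a standard fact of Howe--Moore type.

\begin{lemma}\label{decay}
\begin{enumerate}
\item[(i)] If $\phi,\phi'\in\mathcal H$, then $\langle\phi\circ g,\phi'\rangle\to0$ as $g\to\infty$ in $\bar G_n$.
\item[(ii)] The flow $U^\theta$ is mixing for each $\theta\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\pi$ be the Koopman representation of $\bar G_n$ in $\mathcal H$, and let $\mathsf P$ be the spectral measure of $\pi|_W$ on the dual space $W^*$. There are no non-zero $W$-invariant vectors, so $\mathsf P(\{0\})=0$. Also $\pi(A)\mathsf P(B)\pi(A)^{-1}=\mathsf P(A\cdot B)$ for the dual action of $\Sp(2n,\R)$. That action is transitive on $W^*\setminus\{0\}$, hence $\mathsf P$ is absolutely continuous.

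By density, we may assume that $\phi,\phi'$ lie in the range of $\mathsf P(B)$ for a ball $B$. It suffices to consider two kinds of sequences $g_k=(A_k,w_k)\to\infty$. If $A_k$ converges, then $w_k\to\infty$ and the Riemann--Lebesgue lemma applies. If $A_k\to\infty$, then the shortest axis of the ellipsoid $A_k\cdot B$ tends to $0$. Hence $\operatorname{Leb}(B\cap A_k\cdot B)\to0$ and
\[
|\langle\pi(g_k)\phi,\phi'\rangle|\le\|\phi\|\,\|\mathsf P(B\cap A_k\cdot B)\phi'\|\to0.
\]

(ii) Decompose $L^2(X_n)$ into the subspaces on which $c(z)$ acts by $e^{2\pi ikz}$, $k\in\Z$. For $k\ne0$, the first relation in \eqref{rel} shows that the spectral type of $U^\theta$ on the $k$-th subspace is quasi-invariant under all translations. So it is Lebesgue. The subspace with $k=0$ is $\mathcal H\oplus L^2(Y_n)$. Here we apply (i) to $\mathcal H$ and the Howe--Moore theorem \cite{HM} to the functions of zero mean on $Y_n$.
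\end{proof}

Let $\Gamma_n^*$ be the normalizer of $\Gamma_n$ in $G_n$. By a \emph{two-sided translation} of $X_n$ we mean a map
\[
R_{g,k}:h\Gamma_n\mapsto ghk\Gamma_n,\qquad g\in G_n,\ k\in\Gamma_n^*.
\]

\begin{lemma}\label{affine}
\begin{enumerate}
\item[(i)] The subgroup $\Gamma_nc(\R)$ has finite index in $\Gamma_n^*$.
\item[(ii)] Let $R\in\Aut(X_n,\mu_n)$ and let $\alpha$ be an automorphism of $\g_n$. Suppose that the law of $(x,Rx)$ is invariant under the connected subgroup of $G_n\times G_n$ whose Lie algebra is the graph of $\alpha$. Then $R$ is a two-sided translation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $(A,w,z)\in\Gamma_n^*$, then $A$ preserves $\Z^{2n}$. So $A$ belongs to one of the finitely many cosets of $\Delta$ in $\Sp(2n,\Z)$. If $A=1$, then this element conjugates $(1,w',0)$ to $(1,w',2\omega(w,w'))$ for every $w'\in\Z^{2n}$, and hence $2w\in\Z^{2n}$. This proves (i).

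(ii) We first describe the automorphisms of $\g_n$. By the Levi--Malcev theorem, each of them preserves $\mathfrak{sp}_{2n}$ after composition with $\operatorname{Ad}$ of an element of $H$. It then also preserves the center $\R Z$ and the subspace $W=[\mathfrak{sp}_{2n},\operatorname{rad}\g_n]$. Say it acts on $\R Z$ by a scalar $m$ and on $W$ by a matrix $B$. The bracket relations show that $\omega(Bw,Bw')=m\,\omega(w,w')$, and that it acts on $\mathfrak{sp}_{2n}$ as conjugation by $B$. So it is the differential of
\[
a_B(A,w,z):=(BAB^{-1},Bw,mz).
\]
Thus every automorphism of $\g_n$ integrates to $G_n$, and every automorphism of $G_n$ is some $a_B$ followed by conjugation by an element of $H$.

Let $a$ be the automorphism of $G_n$ with differential $\alpha$. By assumption, $R\circ g=a(g)\circ R$ for each $g\in G_n$. So the map $h\mapsto a(h)^{-1}R(h\Gamma_n)$ is a.e. invariant under each left translation of $G_n$, and hence is a.e. equal to a constant $g_0\Gamma_n$. With $a_0(h):=g_0^{-1}a(h)g_0$ we get
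\[
R(h\Gamma_n)=g_0a_0(h)\Gamma_n\quad\text{for a.e. }h\in G_n.
\]
Since $R$ is well defined and one-to-one mod $0$, we have $a_0(\Gamma_n)=\Gamma_n$.

Let $B$ and $m$ correspond to $a_0$. The maps induced by $a_0$ on $c(\R)$, $H/c(\R)$ and $G_n/H$ give, respectively,
\[
m=\pm1,\qquad B\Z^{2n}=\Z^{2n},\qquad B\Delta B^{-1}=\Delta.
\]
So the reduction of $B$ mod $7$ normalizes $O$. It therefore preserves the sum of the images of $A-1$, $A\in O$, which is the span of $p_1,q_1$. Its determinant on this plane is $m$. By \eqref{chiral}, $m=1$. Hence $B$ is symplectic and $a_0$ is inner: $a_0(h)=k^{-1}hk$ with $k\in\Gamma_n^*$. Thus $R=R_{g_0k^{-1},k}$.
\end{proof}

\section{Two auxiliary lemmas}

By \eqref{rel}, the map $b(\eta-\theta)$ conjugates $U^\theta$ to $U^\eta$. The first lemma provides a function that is almost invariant under these conjugacies when $\eta-\theta$ is of moderate size. When $\eta-\theta$ is very large, it is far from invariant under any conjugating two-sided translation.

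\begin{lemma}\label{marker}
For each $n\ge3$, there are a Borel function $f_n:X_n\to\{-1,1\}$ and a real $M_n\ge1$ such that
\begin{enumerate}
\item[(a)] $f_n\circ c(z)=f_n$ for all $z\in\R$;
\item[(b)] $\mu_n(f_n\circ g\ne f_n)\le2^{-n}$ for each $g$ in the set
\[
\Sigma:=\{u(t),b(t)\mid |t|\le n\}\cup\{d(s)\mid n^{-1}\le|s|\le n\};
\]
\item[(c)] $|\int f_n\,d\mu_n|\le\frac12$;
\item[(d)] if $R$ is a two-sided translation with $RU^\theta_t=U^\eta_tR$ for all $t$, and $|\eta-\theta|>M_n$, then $|\int f_n\cdot(f_n\circ R)\,d\mu_n|\le\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the function on $\bar X_n$, so (a) will be automatic. Let $\Pi$ be the conditional expectation onto $L^2(Y_n)$.

By \eqref{rel}, the images in $\bar G_n$ of the elements $u(t)b(v)d(s)$ form a three-dimensional solvable Lie group $P$. We regard $\Sigma$ as a subset of $P$ and write $|\cdot|$ for a right Haar measure on $P$. Fix a compact set $\Sigma_0\subset P$ with $|\Sigma_0|=1$ and put $\Sigma_1:=\Sigma_0\cup\Sigma_0\Sigma$. Choose $\varepsilon>0$ with $\varepsilon|\Sigma_1|<2^{-n-2}$. As $P$ is amenable, there is a compact set $F\subset P$ with
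\[
|Fg\,\triangle\,F|<\varepsilon^2|F|\quad\text{for all }g\in\Sigma_1.
\]

Fix a Riemannian metric on $\bar X_n$. Given $\delta>0$, take a locally finite Borel partition $\mathcal Q$ of $\bar X_n$ into sets of diameter less than $\delta$. For $x\in\bar X_n$, define a finitely supported unit vector $\xi_x\in\ell^2(\mathcal Q)$ by
\[
\xi_x(Q):=\bigl(|\{h\in F\mid hx\in Q\}|/|F|\bigr)^{1/2}.
\]
For $g\in\Sigma_1$ we have
\[
\|\xi_{gx}-\xi_x\|^2\le\sum_Q|\xi_{gx}(Q)^2-\xi_x(Q)^2|\le|Fg\,\triangle\,F|/|F|<\varepsilon^2.
\]
Let $(\gamma_Q)_{Q\in\mathcal Q}$ be independent standard Gaussian variables, and consider the random function
\[
f(x):=\operatorname{sign}\sum_Q\gamma_Q\xi_x(Q),\qquad\text{where }\operatorname{sign}0:=1.
\]
The probability that $f(x)\ne f(x')$ is the angle between $\xi_x$ and $\xi_{x'}$ divided by $\pi$. This is at most $\|\xi_x-\xi_{x'}\|$. Hence $\rho(g):=\mu_n(f\circ g\ne f)$ satisfies
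\begin{equation}\label{first}
\mathbb E\int_{\Sigma_1}\rho(g)\,dg\le\varepsilon|\Sigma_1|<2^{-n-2}.
\end{equation}

Next, $\|\Pi f\|^2=\int f(x)f(x')\,d\nu(x,x')$, where $\nu$ is the relatively independent square of $\bar X_n$ over $Y_n$. The fibers over $Y_n$ have dimension $2n>3=\dim P$. So $x'\notin Px$ for $\nu$-a.e. $(x,x')$. For such a pair, the compact sets $Fx$ and $Fx'$ are disjoint. Once $\delta$ is less than the distance between them, $\xi_x\perp\xi_{x'}$ and $\mathbb E\,f(x)f(x')=0$. By dominated convergence, we can choose $\delta$ so that
\begin{equation}\label{second}
\mathbb E\,\|\Pi f\|^2<\tfrac18.
\end{equation}
By \eqref{first}, \eqref{second} and Markov's inequality, some realization $f_n$ of $f$ satisfies both
\[
\int_{\Sigma_1}\rho(g)\,dg\le2^{-n-1}\quad\text{and}\quad\|\Pi f_n\|^2\le\tfrac14.
\]
The second inequality implies (c). The function $\rho$ is symmetric and subadditive, so $\rho(g)\le\rho(h)+\rho(hg)$. For $g\in\Sigma$, integrating this over $h\in\Sigma_0$ gives (b).

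It remains to find $M_n$. Let $R=R_{g,k}$ conjugate $U^\theta$ to $U^\eta$. Then the one-parameter groups $gu(t)c(\theta t)g^{-1}$ and $u(t)c(\eta t)$ act in the same way on $X_n$. Since $\Gamma_n$ is discrete, they coincide. Thus
\[
gu(1)g^{-1}=u(1)c(\eta-\theta).
\]
The left-hand side is a continuous function of the image of $g$ in $\bar G_n$. So this image lies outside any prescribed compact set when $|\eta-\theta|$ is large enough.

Put $\phi:=f_n-\Pi f_n\in\mathcal H$. Two-sided translations preserve both $L^2(Y_n)$ and $\mathcal H$. Therefore
\[
|\langle f_n\circ R,f_n\rangle|\le\tfrac14+|\langle(\phi\circ R_{1,k})\circ g,\phi\rangle|.
\]
By Lemma \ref{affine}(i), there are only finitely many functions $\phi\circ R_{1,k}$. By Lemma \ref{decay}(i), the last term is at most $\frac14$ as soon as $|\eta-\theta|$ exceeds some $M_n\ge1$.
\end{proof}

Given a flow $V$ and a $\{-1,1\}$-valued function $\varphi$ on its space, we write
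\[
\partial_t\varphi:=\varphi\cdot(\varphi\circ V_t).
\]
The second lemma says when an infinite product of independent coboundaries can be a coboundary.

\begin{lemma}\label{product}
Let $V$ be the product of flows $V^{(i)}$ on probability spaces $\Omega_i$, $i\ge0$, where $V^{(0)}$ is ergodic and the other flows are mixing. Let $\varphi$ on $\Omega:=\prod_i\Omega_i$ and $\varphi_i$ on $\Omega_i$ be measurable functions with values in $\{-1,1\}$. Suppose that for each $t$,
\[
\partial_t\varphi(x)=\prod_{i\ge0}\partial_t\varphi_i(x_i)\quad\text{for a.e. }x\in\Omega,
\]
with only finitely many factors different from $1$ at a.e. point. Then $|\int\varphi_i|\to1$ as $i\to\infty$.
\end{lemma}

\begin{proof}
Fix $i\ge1$ and let $\Pi_i$ denote integration over the $i$-th coordinate. Put $\zeta(x):=\varphi(x)\varphi_i(x_i)$. By assumption, $\partial_t\zeta$ does not depend on $x_i$.

For $(x,x_i')\in\Omega\times\Omega_i$, let $x'$ be $x$ with $x_i$ replaced by $x_i'$. The function $\zeta(x)\zeta(x')$ is invariant under the ergodic flow $V\times V^{(i)}$, so it is a constant $\pm1$. Its integral is $\|\Pi_i\zeta\|^2\ge0$. Hence $\|\Pi_i\zeta\|=1$, i.e. $\zeta$ does not depend on $x_i$. It follows that $\Pi_i\varphi=\zeta\int\varphi_i$, and so $\|\Pi_i\varphi\|=|\int\varphi_i|$. Finally, $\Pi_i\varphi\to\varphi$ in $L^2$, because functions of finitely many coordinates are dense.
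\end{proof}

\section{Proof of the main results}

Let $J$ be the set of two-element subsets of $\N$, viewed as the edges of the complete graph. Let $\mathcal C$ be the family of finite sets $C\subset J$ in which every vertex has even degree. It is a countable group under symmetric difference. Let $K$ be its compact dual group. We put
\[
\I:=\{3,4,\dots\}\times J,\qquad (X,\mu):=\prod_{(n,j)\in\I}(X_n,\mu_n),\qquad\widetilde X:=X\times K,
\]
and give $\widetilde X$ the product of $\mu$ and Haar measure. For $C\in\mathcal C$, let $\chi_C(x,\kappa):=\kappa(C)\in\{-1,1\}$. Then
\begin{equation}\label{fourier}
L^2(\widetilde X)=\bigoplus_{C\in\mathcal C}L^2(X)\chi_C.
\end{equation}

Call a family $g=(g_{n,j})\in\prod_{(n,j)\in\I}G_n$ \emph{admissible} if
\[
\sum_n\mu_n(f_n\circ g_{n,j}\ne f_n)<\infty\quad\text{for each }j\in J.
\]
The admissible families form a group. By the Borel--Cantelli lemma, for admissible $g$ and a.e. $x\in X$, the formula
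\[
\psi_g(x)(C):=\prod_{j\in C}\prod_{n\ge3}f_n(g_{n,j}x_{n,j})f_n(x_{n,j}),\qquad C\in\mathcal C,
\]
defines an element $\psi_g(x)\in K$. Put $\widetilde g(x,\kappa):=(gx,\psi_g(x)\kappa)$. Since $\psi_{gg'}(x)=\psi_g(g'x)\psi_{g'}(x)$, the map $g\mapsto\widetilde g$ is a homomorphism to $\Aut(\widetilde X)$.

By Lemma \ref{marker}(a),(b), the following families are admissible:
\begin{itemize}
\item[---] the families with all entries $u(t)$, or all entries $d(s)$;
\item[---] $(c(z_{n,j}))$ for an \emph{arbitrary} $z\in\R^\I$;
\item[---] $(b(v_{n,j}))$ for a \emph{bounded} $v\in\R^\I$.
\end{itemize}
Denote the corresponding transformations of $\widetilde X$ by $\mathbf u(t)$, $\mathbf d(s)$, $\mathbf c(z)$ and $\mathbf b(v)$. For $\theta\in\R^\I$, we define
\[
T^\theta_t:=\mathbf u(t)\,\mathbf c(t\theta).
\]
The estimate in Lemma \ref{marker}(b) is uniform for bounded $t$, so $\mathbf u$ is continuous. The map $\mathbf c$ is a continuous action of the compact group $(\R/\Z)^\I$. Hence $T^\theta$ is a flow, and it depends continuously on $\theta\in\R^\I$. It is a $K$-extension of the product of the flows $U^{\theta_{n,j}}$, and this product is mixing by Lemma \ref{decay}(ii). Each summand in \eqref{fourier} is $T^\theta$-invariant, and
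\begin{equation}\label{cocycle}
\partial_t\chi_C=\prod_{j\in C}\prod_{n\ge3}\partial_tf_n(x_{n,j}).
\end{equation}
We let $S:=T^0_1$.

\begin{proposition}\label{flex}
\begin{enumerate}
\item[(i)] If $\theta-\eta$ is bounded, then $T^\theta\cong T^\eta$.
\item[(ii)] $T^\theta\circ s\cong T^{s\theta}$ for all $s\in\R^*$.
\item[(iii)] $T^\theta\in\Fl(S)$ for all $\theta\in\R^\I$.
\item[(iv)] $S$ and all the flows $T^\theta$ are mixing and have zero entropy.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{rel}, for bounded $v$ and for $s\in\R^*$,
\[
\mathbf b(v)T^\theta_t\mathbf b(v)^{-1}=T^{\theta+v}_t,\qquad\mathbf d(s)T^{s\theta}_t\mathbf d(s)^{-1}=T^\theta_{st}.
\]
This gives (i) and (ii).

Let $t\ne0$. Choose $\eta_{n,j}\in[0,1/|t|)$ with $t(\theta_{n,j}-\eta_{n,j})\in\Z$. Then $T^\theta_t=T^\eta_t$ and $\eta$ is bounded. By (i) and (ii),
\[
T^\theta_t=T^\eta_t\cong T^0_t\cong T^0_1=S.
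\]
This proves (iii).

Suppose that $T^0$ is not ergodic. As the flow on $X$ is ergodic, \eqref{fourier} yields a non-zero real invariant function $\varphi(x)\chi_C$ with $C\ne\emptyset$. Its modulus is constant, so we may assume that $\varphi=\pm1$. Then $\partial_t\varphi$ equals the right-hand side of \eqref{cocycle}. Lemma \ref{product} gives $|\int f_n\,d\mu_n|\to1$, contrary to Lemma \ref{marker}(c). So $T^0$ is ergodic.

The spectral type of $T^0$ on the functions of zero mean thus has no atom at $0$. By (ii), it is quasi-invariant under multiplication by $\R^*$. Hence it is Lebesgue, and $S$ is mixing. Unipotent flows have zero entropy, and this property passes to countable products and compact group extensions. So $S$ has zero entropy. The assertions about $T^\theta$ now follow from $T^\theta_1\cong S$.
\end{proof}

We now show that isomorphisms of \emph{flows} are rigid. Let $\Phi\in\Aut(\widetilde X)$ satisfy $\Phi T^\theta_t=T^\eta_t\Phi$ for all $t$. We denote by $x'=(x'_{n,j})$ the $X$-coordinate of $\Phi(x,\kappa)$, and regard $x$ and $x'$ as random variables on $\widetilde X$.

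\begin{proposition}\label{rigid}
There are permutations $\sigma_n$ of $J$ and two-sided translations $R_{n,j}$ of $X_n$ such that
\[
x'_{n,j}=R_{n,j}\,x_{n,\sigma_n(j)}\quad\text{for all }(n,j)\in\I.
\]
\end{proposition}

\begin{proof}
Fix $(n,j)$ and write $y:=x'_{n,j}$. Let $\lambda$ be the law of $(x,y)$ on $X\times X_n$, and let $\mathfrak F$ be the $\sigma$-algebra generated by $(x,y)$. The product of the flows $U^{\theta_i}$, $i\in\I$, and $U^{\eta_{n,j}}$ preserves $\lambda$. It is a factor of $T^\theta$, so it is ergodic.

\smallskip
\emph{Step 1. $\mathfrak F$ is generated by $x$ and those $\chi_C$ that are $\mathfrak F$-measurable.}

The $\sigma$-algebra $\mathfrak F$ is invariant, and $\partial_t\chi_C$ is a function of $x$. So $\chi_C\,\mathbb E(\chi_C\mid\mathfrak F)$ is $T^\theta$-invariant, hence constant. Therefore either $\mathbb E(\chi_C\mid\mathfrak F)=0$ or $\chi_C$ is $\mathfrak F$-measurable. The claim follows from \eqref{fourier}.

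\smallskip
\emph{Step 2. The map $\tau(x,y):=(x,c(\frac13)y)$ does not preserve $\lambda$.}

Suppose that it does. Let $\chi_C=\varphi(x,y)$ be $\mathfrak F$-measurable. The map $\tau$ commutes with the flow, and $\partial_t\varphi$ depends only on $x$. So $\varphi\cdot(\varphi\circ\tau)$ is invariant, and $\varphi\circ\tau=\pm\varphi$. Since $\tau^3$ is the identity, the sign is $+$. By Step 1, $\tau$ is the identity mod $\lambda$. But $\tau$ has no fixed points.

\smallskip
\emph{Step 3. There is an index $i_0=(n,j')$ such that $(x_{i_0},y)$ is independent of $(x_i)_{i\ne i_0}$. The law $\lambda_0$ of $(x_{i_0},y)$ is invariant under a connected group whose Lie algebra is the graph of an automorphism of $\g_n$.}

For $i=(k,l)\in\I$, write $G_i:=G_k$ and $\g_i:=\g_k$. By Step 2, for every sufficiently large finite set $\I_0\subset\I$, the law of $((x_i)_{i\in\I_0},y)$ is not $\tau$-invariant. Apply Theorem \ref{ratner} to this law. We obtain a group $L$ with Lie algebra
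\[
\mathfrak l\subset\Bigl(\bigoplus_{i\in\I_0}\g_i\Bigr)\oplus\g_n.
\]
Both marginals of the law are Haar measures, and an orbit of a group of smaller dimension is Haar null. So $\mathfrak l$ projects onto each of the two summands. Hence $\mathfrak l\cap(0\oplus\g_n)$ is an ideal of $\g_n$. If it were non-zero, it would contain $Z$ by (L1), and $L$ would contain $\tau$. So it is zero, and $\mathfrak l$ is the graph of a surjective homomorphism
\[
\alpha:\bigoplus_{i\in\I_0}\g_i\to\g_n.
\]

The images $\alpha(\g_i)$ are pairwise commuting perfect ideals of $\g_n$. By (L2), exactly one of them, say $\alpha(\g_{i_0})$, equals $\g_n$, and the others vanish. By (L3), $i_0=(n,j')$ for some $j'$, and $\alpha|_{\g_{i_0}}$ is an automorphism. This gives the asserted invariance of $\lambda_0$. Moreover, $L$ contains $G_i$ for each $i\in\I_0\setminus\{i_0\}$. A homogeneous space has at most one invariant probability measure, so $(x_{i_0},y)$ is independent of $(x_i)_{i\in\I_0\setminus\{i_0\}}$.

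The measure $\lambda_0$ is concentrated on an orbit of a group of dimension $\dim G_n$, so it is not the product measure. Thus $i_0$ is the only index in $\I_0$ for which $x_i$ and $y$ are dependent. It therefore does not change when $\I_0$ increases. Letting $\I_0$ exhaust $\I$ completes the step.

\smallskip
\emph{Step 4. The variable $y$ is a function of $x_{i_0}$.}

Suppose that $\chi_C=\varphi(x,y)$ for some $C\ne\emptyset$. By Step 3, $(X\times X_n,\lambda)$ is the product of $\Omega_0:=(X_n\times X_n,\lambda_0)$ and the remaining coordinates of $X$. The flow on $\Omega_0$ is ergodic, and the flows on the other factors are mixing. By \eqref{cocycle} and Lemma \ref{product}, $|\int f_k\,d\mu_k|\to1$ as $k\to\infty$. This contradicts Lemma \ref{marker}(c). So, by Step 1, $y$ is a function of $x$. By Step 3, it depends only on $x_{i_0}$.

\smallskip
We have shown that $x'_{n,j}=R_{n,j}\,x_{n,\sigma_n(j)}$ for some maps $\sigma_n:J\to J$ and some measure preserving maps $R_{n,j}$. The same argument for $\Phi^{-1}$ expresses each $x_{n,j}$ as a function of a single $x'_{n,\sigma_n'(j)}$. Distinct coordinates are independent, so $\sigma_n$ and $\sigma_n'$ are mutually inverse and each $R_{n,j}$ is invertible. By Step 3 and Lemma \ref{affine}(ii), $R_{n,j}$ is a two-sided translation.
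\end{proof}

Permutations of $\N$ act naturally on $J$.

\begin{proposition}\label{invariant}
If $T^\theta\cong T^\eta$, then there is a permutation $\sigma$ of $\N$ such that for each $j\in J$,
\[
|\eta_{n,j}-\theta_{n,\sigma(j)}|\le M_n\quad\text{for all sufficiently large }n.
\]
\end{proposition}

\begin{proof}
Let $\Phi$, $\sigma_n$ and $R_{n,j}$ be as above. Then $R_{n,j}$ conjugates $U^{\theta_{n,\sigma_n(j)}}$ to $U^{\eta_{n,j}}$. Fix $C\in\mathcal C$ and put $\chi':=\chi_C\circ\Phi$. By \eqref{cocycle} and Proposition \ref{rigid}, with respect to $T^\theta$ we have
\begin{equation}\label{pull}
\partial_t\chi'=\prod_{j\in C}\prod_{n\ge3}\partial_t(f_n\circ R_{n,j})(x_{n,\sigma_n(j)})=:\beta_t(x).
\end{equation}
Take a non-zero component $h(x)\chi_D$ of $\chi'$ in the decomposition \eqref{fourier}. Composition with $T^\theta_t$ multiplies $\chi'$ by $\beta_t(x)$, so it does the same to this component. Hence $h(x)\chi_D\chi'$ is invariant, and so is a non-zero constant. Therefore $\varphi:=\chi_D\chi'$ is a function of $x$ alone.

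Multiplying \eqref{pull} by \eqref{cocycle} for $D$, we obtain
\[
\partial_t\varphi=\prod_{(n,j)\in\I}\partial_t\varphi_{n,j}(x_{n,\sigma_n(j)}),\qquad
\varphi_{n,j}:=(f_n\circ R_{n,j})^{1_C(j)}\,f_n^{1_D(\sigma_n(j))}.
\]
By Lemma \ref{product}, $|\int\varphi_{n,j}\,d\mu_n|>\frac12$ for all but finitely many $(n,j)$. By Lemma \ref{marker}(c), this inequality fails whenever exactly one of the two exponents equals $1$. Using Lemma \ref{marker}(d) when both equal $1$, we conclude that for all large $n$,
\begin{equation}\label{eventual}
\sigma_n(C)=D\quad\text{and}\quad|\eta_{n,j}-\theta_{n,\sigma_n(j)}|\le M_n\ \text{ for each }j\in C.
\end{equation}

Every edge $j$ is the only common edge of some two triangles, and triangles belong to $\mathcal C$. So \eqref{eventual} shows that $\sigma_n(j)$ is eventually constant. Denote its eventual value by $\sigma(j)$. The same argument for $\Phi^{-1}$ applies to $\sigma_n^{-1}$. Hence $\sigma$ is a permutation of $J$ with $\sigma(\mathcal C)=\mathcal C$, and the required inequality holds.

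It remains to see that $\sigma$ comes from a permutation of the vertices. The triangles are exactly the three-element members of $\mathcal C$, and two distinct edges meet if and only if they lie in a common triangle. So $\sigma$ permutes the maximal infinite families of pairwise meeting edges. These families are the stars $\{j\in J\mid k\in j\}$, $k\in\N$. Each edge is the intersection of the stars of its two ends. Hence $\sigma$ is induced by a permutation of $\N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
For a function $r:J\to\R$, put
\[
T^{[r]}:=T^\theta,\qquad\text{where }\theta_{n,j}:=nM_n\,r(j).
\]
By Proposition \ref{flex}, $T^{[r]}$ is a mixing flow of zero entropy in $\Fl(S)$, and $T^{[r]}\circ s\cong T^{[sr]}$. We claim that
\begin{equation}\label{class}
T^{[r]}\cong T^{[r']}\iff r'=r\circ\sigma\text{ for some permutation $\sigma$ of $\N$.}
\end{equation}
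If the flows are isomorphic, Proposition \ref{invariant} gives $\sigma$ such that, for each $j$, $|r'(j)-r(\sigma(j))|\le1/n$ for all large $n$. So $r'=r\circ\sigma$. Conversely, if $r'=r\circ\sigma$, then the map $(x,\kappa)\mapsto((x_{n,\sigma(j)})_{n,j},\kappa\circ\sigma)$ is an isomorphism. This proves \eqref{class}.

(i) For $\Lambda=\R^*$, take $r=0$. If $\Lambda$ is at most countable, choose pairwise disjoint edges $j_a$, $a\in\Lambda$. Put $r(j_a):=a$, and $r:=0$ on the other edges. Then $sr$ is of the form $r\circ\sigma$ if and only if $s\Lambda=\Lambda$. By \eqref{class}, $I(T^{[r]})=\Lambda$. The case $\Lambda=\{1\}$ is Theorem \ref{A}.

(ii) The graphs on $\N$ form the compact space $\{0,1\}^J$. The map $r\mapsto T^{[r]}$ is continuous on it and has the required property by \eqref{class}. Isomorphism of countable graphs is complete analytic \cite{FS}, and isomorphism of flows is analytic.

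(iii) For a real sequence $v=(v_n)_{n\ge3}$, let $T(v):=T^\theta$ with $\theta_{n,j}:=v_n$. This flow belongs to $\Fl(S)$ and depends continuously on $v$. If $v-v'\in c_0$, then $T(v)\cong T(v')$ by Proposition \ref{flex}(i). If $T(v)\cong T(v')$, then $|v_n-v_n'|\le M_n$ for all large $n$ by Proposition \ref{invariant}. So for each $v$, the set $\{v'\mid T(v')\cong T(v)\}$ is contained in a $\sigma$-compact subset of the space of real sequences, and is therefore meager.

The translation action of $c_0$ on that space is turbulent. By Hjorth's theorem, every Borel map to countable structures that sends $c_0$-orbits into isomorphism classes sends a comeager set into a single class (see \cite[Chapter 3]{Hj} for both facts). A complete Borel invariant of $T(v)$ would be such a map with all classes having meager preimages. This is a contradiction.
\end{proof}

\section{Concluding remarks}

\subsection*{4.1}
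An absolutely continuous component in the spectrum is unavoidable in such examples. We include the short argument, which is probably known. \emph{If $T$ has singular spectrum and $T'$ is any flow, then for Lebesgue-a.e. $t$, every isomorphism of $T_t$ with $T_t'$ is an isomorphism of the flows.}

Let $V$ and $V'$ be the Koopman representations of $T$ and $T'$. By Fubini's theorem, the spectral type of $V$ is singular with respect to almost every translate of that of $V'$. So, for a.e. $t$, the representation $V$ is disjoint from $s\mapsto e^{2\pi iks/t}V'_s$ for all integers $k\ne0$. Suppose that $\Psi V_t=V'_t\Psi$ for such a $t$ and a unitary operator $\Psi$. The function $s\mapsto V'_{-s}\Psi V_s$ has period $t$, and its $k$-th Fourier coefficient intertwines $V_s$ with $e^{2\pi iks/t}V'_s$. So these coefficients vanish for $k\ne0$, and $\Psi V_s=V'_s\Psi$ for all $s$.

\subsection*{4.2}
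If $E(T)=\R^*$, then the entropy of $T$ is $0$ or $\infty$. Both values are compatible with $I(T)=\{1\}$. Indeed, let $T$ be as in Theorem \ref{A} and let $B$ be the Bernoulli flow of infinite entropy. Then $E(T\times B)=\R^*$. Also $I(T\times B)=\{1\}$, because $T$ is the Pinsker factor of $T\times B$. We do not know the answer to the following question:
\begin{quote}
\emph{can the flow in Theorem \ref{A} be replaced with a $K$-flow, or with a smooth flow on a compact manifold?}
\end{quote}

\subsection*{4.3}
The proof of Proposition \ref{rigid} relies on the classification of \emph{finite} invariant measures. So it does not apply in the setting of \cite{DaP}, and we leave open whether there are two non-isomorphic infinite measure preserving flows whose time-$t$ maps are isomorphic and have infinite ergodic index for every $t\ne0$.

\end{document}
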